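\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\cpl}{\operatorname{cpl}}
\newcommand{\mcpl}{\operatorname{mcpl}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Nr}{\operatorname{Nr}}
\newcommand{\gen}{\operatorname{gen}}
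\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\tG}{\widetilde{\mathbf G}}
\newcommand{\tH}{\widetilde{\mathbf H}}
\newcommand{\tL}{\widetilde{\mathbf L}}
\newcommand{\tM}{\widetilde{\mathbf M}}
\newcommand{\tN}{\widetilde{\mathbf N}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\gl}{\mathfrak{gl}}
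\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cont}{\mathsf c}
\newcommand{\tam}{\mathsf m}
\newcommand{\Av}{\mathsf A}
\newcommand{\de}{\,\mathrm d}

\begin{document}

\title[Adelic periods of groups generated by unipotents]{Effective equidistribution of adelic periods of groups generated by unipotents, uniformly in the number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that adelic periods equidistribute at a polynomial rate for every pair of groups $\bH\subset\bG\subset\SL_N$ whose radicals are unipotent. The quotient need not be compact, the acting group need not have a spectral gap, and the exponents depend on $N$ alone. This extends a theorem of Einsiedler, Lindenstrauss, Mohammadi and Wieser, which concerns anisotropic semisimple groups over number fields of bounded degree. We also prove a converse: for every period, the error term is optimal up to the value of the exponent. The proof compares generic points at one finite place, gains invariance at another, and averages over the choice of both.

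As an application, we obtain a local-global principle for primitive representations of quadratic lattices in codimension at least three. Its threshold is a power of the discriminants of the lattice and the field, with an exponent depending only on the rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many questions about integer points can be restated as questions about closed orbits in arithmetic quotients. When the acting group is generated by unipotent elements, the qualitative picture is complete. Building on Ratner's measure classification \cite{Ratner} and on the linearization technique of Dani and Margulis \cite{DM}, Mozes and Shah \cite{MS} proved that non-zero limits of such periodic measures are again periodic. Gorodnik and Oh \cite{GO} gave an adelic version for semisimple groups that are isotropic at a fixed place. Ellenberg and Venkatesh \cite{EV} used results of this kind to prove a local-global principle for quadratic forms.

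For periodic orbits of a real semisimple group with finite centralizer, a polynomial rate was obtained by Einsiedler, Margulis and Venkatesh \cite{EMV}. Wieser \cite{Wieser} removed the condition on the centralizer. Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV} treated adelic periods of maximal semisimple subgroups without any splitting condition. The work closest to ours is that of Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}. They allow arbitrary semisimple subgroups, and bound the error in terms of the least complexity of an intermediate period.

The main theorem of \cite{ELMW} has three restrictions. The ambient quotient is compact, both groups are semisimple, and the exponents depend on the degree of the ground field. In this paper we remove all three. The result is an effective adelic theorem for the whole class of groups that appears in the theorem of Mozes and Shah.

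This class contains the unipotent groups, whose periods have no spectral gap. Polynomial rates for real unipotent orbits are known in the horospherical case, on nilmanifolds \cite{GT}, and for a growing list of other pairs of groups; see for instance \cite{LMW,Lin,LMY}. Those works also treat orbits that are not periodic, about which we say nothing. Our proof does not use them.

\subsection{Equidistribution of adelic periods}

Throughout, $F$ is a number field of degree $d$, $\A$ is its ring of adeles, and
\[
D=2|\disc(F)|.
\]
Absolute values are normalized as moduli of Haar measure, so that the product formula holds. We write $\|\cdot\|_v$ for the maximum norm in standard coordinates, and $\cont(\xi)=\prod_v\|\xi_v\|_v$ for the content of an adelic vector. For $g\in\GL_N(\A)$ put
\[
\|g\|=\prod_v\max\big(1,\|g_v\|_v,\|g_v^{-1}\|_v\big).
\]
If $V\subset\gl_N(F)$ is a subspace and $\xi_V$ spans its top exterior power, put
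\[
\cpl(V,g)=\cont(\Ad(g^{-1})\xi_V),\qquad \height(V)=\cpl(V,e).
\]

A connected $F$-subgroup $\bL<\SL_N$ is of \emph{class $\cH$} if its radical is unipotent, or equivalently if it is generated by unipotent elements over $\overline F$. We write $\fl$ for its Lie algebra over $F$ and set $\height(\bL)=\height(\fl)$. The simply connected cover $\tL$ is the semidirect product of a simply connected semisimple group and the radical. The quotient $[\tL]=\tL(F)\backslash\tL(\A)$ has an invariant probability measure. Norms and actions of elements of $\tL$ are those of their images in $\SL_N$.

Let $\bH\subsetneq\bG$ be of class $\cH$. The ambient space is $X=[\tG]$, with probability measure $\mu_X$ and complexity $\cpl(X)=\height(\bG)$. The inclusion lifts uniquely to a homomorphism $\tH\to\tG$. Given $g\in\tG(\A)$, the \emph{period} $Y=Y_{\bH,g}\subset X$ is the image of $[\tH]$ under $h\mapsto hg$, and $\mu_Y$ is the image of the invariant probability measure. Following \cite{ELMW}, we define
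\begin{gather*}
\cpl(Y)=\cpl(\fh,g),\\
\mcpl(Y)=\min\{\cpl(Y_{\bM,g}):\bH\subset\bM\subsetneq\bG,\ \bM\text{ of class }\cH\}.
\end{gather*}

The level $\lev(f)$ of a function $f$ on $X$ is the least norm of an ideal $\fq$ such that $f$ is invariant under all elements of $\tG(\A_f)$ that are integral and congruent to $1$ modulo $\fq$. For $v\mid\infty$ and $Z\in\gl_N(F_v)$, let $|Z|$ be the largest ordinary modulus of an entry. Define
\[
\cS_j(f)=\sup\|Z_1\cdots Z_rf\|_\infty .
\]
Here $r\ge0$, each $Z_i$ lies in $\fg\otimes F_v$ for some $v\mid\infty$ and has $|Z_i|\le1$, and at most $j$ of the $Z_i$ belong to any one place. The norm $\|f\|_{C^1}$ is the same supremum restricted to $r\le1$. For $F=\Q$ it equals $\cS_1(f)$. We always assume that $f$ has finite level and that the derivatives in question are continuous.

\begin{theorem}\label{thm:main}
There is $A\ge1$, depending only on $N$, with the following property. Let $F$ be any number field, let $\bH\subsetneq\bG$ be subgroups of $\SL_N$ of class $\cH$, let $g\in\tG(\A)$, and let $Y=Y_{\bH,g}$. Put
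\[
\mathcal E=\frac{(D\cpl(X))^{A}}{\mcpl(Y)^{1/A}} .
\]
Then for every function $f$ on $X$,
\begin{align}
|\mu_Y(f)-\mu_X(f)|&\le\mathcal E\,\lev(f)\,\cS_1(f),\label{eq:main}\\
|\mu_Y(f)-\mu_X(f)|&\le d\,\big(\mathcal E\lev(f)\big)^{1/d}\,\|f\|_{C^1}.\label{eq:mainC1}
\end{align}
\end{theorem}

If $\bG$ is semisimple and anisotropic, then all its subgroups of class $\cH$ are semisimple, and $\mcpl(Y)$ is the quantity used in \cite{ELMW}. A function of level $L\in\mathbb N$ in the sense of that paper pulls back to a function on $X$ with $\lev(f)\le L^d$. Thus \eqref{eq:mainC1} contains \cite[Thm.~1.1]{ELMW}. At the other extreme, take $F=\Q$ and $\bH$ unipotent. Then $Y$ projects to a single periodic $\bH(\R)$-orbit in each congruence quotient, and we obtain a polynomial rate for these orbits.

We have not tried to compute $A$. Apart from its value, both estimates are best possible for every period. In particular the root $1/d$ in \eqref{eq:mainC1} is necessary.

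\begin{theorem}\label{thm:converse}
There is $A\ge1$, depending only on $N$, such that the following holds in the setting of Theorem~\ref{thm:main}. Let $\Theta=D\cpl(X)\max(1,\mcpl(Y))$. Then there is a smooth function $f\colon X\to[0,1]$ of level $1$ with
\[
\mu_Y(f)=0,\qquad\mu_X(f)\ge\tfrac12,\qquad\cS_1(f)\le\Theta^A,\qquad\|f\|_{C^1}\le\Theta^{A/d}.
\]
\end{theorem}

The next theorem extends \cite[Thm.~1.2]{ELMW}. Since periods may now lie in the cusp, we need the height of a point $x=[g]$, which we define as $\height(x)=\min_{\gamma\in\SL_N(F)}\|\gamma g\|$.

\begin{theorem}\label{thm:approx}
There is $A\ge1$, depending only on $N$, such that the following holds in the setting of Theorem~\ref{thm:main}. For every $B\ge(D\cpl(X))^A$ there is a group $\bM$ of class $\cH$, with $\bH\subset\bM\subset\bG$, such that $Y'=Y_{\bM,g}$ has complexity at most $B$ and, for all $f$,
\[
|\mu_Y(f)-\mu_{Y'}(f)|\le B^{-1/A}\lev(f)\cS_1(f)+2\sup_{\height(x)>B^{1/A}}|f(x)|.
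\]
\end{theorem}

One cannot enlarge the class $\cH$ to all groups whose periods have finite volume. Theorem~\ref{thm:main} is false for anisotropic tori; see Remark~\ref{rem:tori}.

\subsection{Representations of quadratic forms}

Let $F$ be totally real, and let $(\fL,Q)$ and $(\fM,q)$ be totally definite quadratic lattices over $\mathcal O_F$, with values in $\mathcal O_F$. As in \cite[\S2]{ELMW}, let $r(\fM,\fL)$ be the number of primitive representations of $\fM$ by $\fL$, and let $r(\fM,\gen(\fL))$ be its weighted average over the genus of $\fL$. Let $\mathfrak d\fL$ be the discriminant ideal of the bilinear form $Q(x+y)-Q(x)-Q(y)$. Put $\min(\fM)=\min_{0\ne x\in\fM}|\Nr q(x)|$.

\begin{theorem}\label{thm:qf}
For every $n$ there is $A$, depending only on $n$, such that the following holds over every totally real field. If $\fL$ has rank $n$, and $\fM$ has rank at most $n-3$ and is locally primitively representable by $\fL$, then
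\[
\Big|\frac{r(\fM,\fL)}{r(\fM,\gen(\fL))}-1\Big|\le\frac{(D\Nr(\mathfrak d\fL))^A}{\min(\fM)^{1/A}} .
\]
In particular, $\fL$ represents $\fM$ primitively once $\min(\fM)>(D\Nr(\mathfrak d\fL))^{A^2}$.
\end{theorem}

In \cite[Thm.~2.1]{ELMW} the exponent depends on $d$, and the implied constant depends on $F$ in an unspecified way. For the related problem of representing numbers, not necessarily primitively, by lattices of rank at least five, Kala, Man, Visser and Yatsyna \cite{KMVY} recently found a fully explicit threshold. It is exponential in powers of the two discriminants.

\section{Representations of quadratic forms}

We deduce Theorem~\ref{thm:qf} from Theorem~\ref{thm:main}, using three elementary lemmas from \S\ref{sec:prelim}. Implied constants depend only on $n$. Put $\Delta=D\Nr(\mathfrak d\fL)$ and $\bG=\SO_Q$. For a subspace $W$ of $\fL\otimes F$, let $\bH_W<\bG$ be its pointwise stabilizer.

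\begin{proof}[Proof of Theorem~\ref{thm:qf}]
The identities in \cite[\S2.2 and \S2.3.3]{ELMW} hold over every totally real field. They express $r(\fM,\fL)/r(\fM,\gen(\fL))$ as a convex combination of ratios $\mu_Y(f)/\mu_X(f)$ of the following kind. There are a lattice $\fL_0$ in the spin genus of $\fL$ and a subspace $W$ with $W\cap\fL_0\cong\fM$. The period is $Y=Y_{\bH_W,e}$, and $f$ is the indicator function of the set of $[x]\in X$ with $x\fL_0\in\bG(F)\fL$. It suffices to estimate one such ratio.

Identify $\fL\otimes F$ with $F^n$. Choose $b\in\GL_n(\A)$ that maps the standard lattice to $\fL_0$ at the finite places, and such that $\pm Q\circ b_v$ is the sum of squares at the infinite places. The product formula for $Q(\xi)$ gives $\cont(b^{-1}\xi)\ge n^{-d/2}$ for all $0\ne\xi\in F^n$. Moreover $|\det b|^{-2}=2^{-nd}\Nr(\mathfrak d\fL)$. By Lemma~\ref{lem:reduction} we can change the basis so that $\|b\|\le\Delta^{O(1)}$. Then the height of $Q$, the height of $\bG$ and the level of $f$ are at most $\Delta^{O(1)}$, and $\cS_1(f)=1$. The same use of the product formula and Lemma~\ref{lem:reduction} shows that every point of $X$ has height at most $\Delta^{O(1)}$. Hence $\mu_X(f)\ge\Delta^{-O(1)}$ by Lemma~\ref{lem:volume}.

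Let $\bH_W\subset\bM\subsetneq\bG$ with $\bM$ of class $\cH$. As $\bG$ is anisotropic, $\bM$ is semisimple. By \cite[Lemma~2.5]{ELMW}, the ideal of $\fm$ generated by $\fh_W$ is $\fh_{W'}$ for some $0\ne W'\subset W$. The space $W'$ is the common kernel of this ideal. By Lemma~\ref{lem:heights} it contains a vector $\xi\ne0$ with $\cont(b^{-1}\xi)\le(\Delta\height(\bM))^{O(1)}$. Using Minkowski's bound for ideal classes, rescale $\xi$ so that $\xi\in\fL_0$ and $\prod_{v\nmid\infty}\|b_v^{-1}\xi\|_v\ge D^{-1}$. Then
\[
\min(\fM)\le|\Nr Q(\xi)|\le(\Delta\height(\bM))^{O(1)}.
\]
Thus $\mcpl(Y)\ge\Delta^{-1}\min(\fM)^c$ for some $c=c(n)>0$, and \eqref{eq:main} finishes the proof.
\end{proof}

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Setup}

From now on, implied constants and the positive constants $C,c,K,\kappa,\delta$ depend only on $N$. The values of $C$ and $c$ may change from one statement to the next. Minkowski's bound gives $2^d\le D^2$. Hence a constant loss at every archimedean place costs a factor $D^{O(1)}$ in total. For example, $\|gg'\|\le D^{O(1)}\|g\|\|g'\|$.

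Groups act on functions by $(gf)(x)=f(xg)$. A group $\bL$ of class $\cH$ has no non-trivial characters. Therefore, if $\bL$ normalizes $V$, then
\begin{equation}\label{eq:nochar}
\cpl(V,lg)=\cpl(V,g)\qquad\text{for all }l\in\tL(\A).
\end{equation}

For a finite place $v$, let $\fo_v$ be the ring of integers of $F_v$, let $\varpi=\varpi_v$ be a uniformizer, and let $q_v$ be the size of the residue field. For $V\subset\gl_N(F)$ write $V_v=V\otimes F_v$ and $V_v[0]=V_v\cap\gl_N(\fo_v)$. If $Z\in\fl_v$ is nilpotent, we regard $\exp Z$ as an element of $\tL(F_v)$. Functions of finite level are invariant under the kernel of $\tL(F_v)\to\bL(F_v)$, so we shall not distinguish between elements of $\tL(F_v)$ with the same image.

Suppose that $v$ is unramified and has odd residue characteristic. Then $\exp(\varpi\fl_v[0])$ is the group of elements of $\bL(F_v)$ that are congruent to $1$ modulo $\varpi$. Successive approximation shows that for every basis $Z_1,\dots,Z_n$ of $\fl_v[0]$,
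\begin{equation}\label{eq:hensel}
\exp(\varpi\fl_v[0])=\exp(\varpi\fo_vZ_1)\cdots\exp(\varpi\fo_vZ_n).
\end{equation}

For $T\ge D$, we call a set $\Sigma$ of finite places \emph{$T$-thin} if $\prod_{v\in\Sigma}q_v\le T^{O(1)}$. Such a set has $O(\log T)$ elements. We shall choose places from the sets
\[
\cP(P)=\{v:P<q_v\le P^6\}.
\]
The following lemma is proved in Appendix~\ref{app:places}.

\begin{lemma}\label{lem:places}
There is an absolute constant $C$ such that $\#\cP(P)\ge P$ for all $P\ge D^C$.
\end{lemma}

By the product formula, distinct points of $\mathbb P^1(F)$ of height at most $R$ remain distinct modulo any place with $q_v>2^dR^2$. By Lemma~\ref{lem:places} there are at most $(DR)^{O(1)}$ such points. Consequently
\begin{equation}\label{eq:count}
\#\{\gamma\in\SL_N(F):\|\gamma\|\le R\}\le(DR)^{O(1)}.
\end{equation}

\subsection{Heights}

\begin{lemma}\label{lem:heights}
Let $\mathcal Z\subset\mathbb P^a\times\mathbb P^b$ be a constructible set defined over $\Q$ whose projection to $\mathbb P^a$ has finite fibres. Then $\height(y)\le(D\height(x))^{C(\mathcal Z)}$ for every number field $F$ and every $(x,y)\in\mathcal Z(F)$.
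\end{lemma}

\begin{proof}
Partition $\mathcal Z$ into finitely many pieces, each inside a product of affine charts. We can do this so that, on each piece, every coordinate of $y$ is a root of a non-zero polynomial $p(x,\cdot)$, where $p$ is a fixed polynomial over $\Z$. The height of a root is at most $O_{\mathcal Z}(1)^d$ times the height of the polynomial.
\end{proof}

We use this lemma as follows. Let $T\ge D$, and start with $O(1)$ subspaces, vectors and matrices of height at most $T$. Then sums, intersections, brackets, radicals, generated ideals, annihilators and eigenspaces formed from them have height at most $T^{O(1)}$. The same holds for the coordinates of reduced echelon bases. A non-zero number of height at most $T^{O(1)}$ is a unit outside a $T$-thin set. So if $V$ and $W$ have height at most $T$, then outside a $T$-thin set of places
\begin{equation}\label{eq:saturated}
(V+W)_v[0]=V_v[0]+W_v[0],\qquad[V,W]_v[0]=\big[V_v[0],W_v[0]\big].
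\end{equation}

For a non-zero linear form $\tau$ on $V$, let $\|\tau\|_g$ be the product over all $v$ of its operator norms with respect to $Z\mapsto\|\Ad(g_v^{-1})Z\|_v$. The contraction of $\xi_V$ with $\tau$ spans the top exterior power of $\ker\tau$. Hence
\begin{equation}\label{eq:contraction}
\cpl(\ker\tau,g)\le O(1)^d\,\|\tau\|_g\cpl(V,g).
\end{equation}
The next lemma shows that allowing all Lie subalgebras in the definition of $\mcpl$ would change it by a factor $D^{O(1)}$ at most.

\begin{lemma}\label{lem:core}
Every Lie subalgebra $\fp\subset\mathfrak{sl}_N(F)$ contains a largest subalgebra $\fp'$ that is the Lie algebra of a group of class $\cH$. It satisfies $\cpl(\fp',g)\le D^{O(1)}\cpl(\fp,g)$ for all $g\in\SL_N(\A)$.
\end{lemma}

\begin{proof}
Take a finite extension $E/F$ over which the irreducible constituents of the $\fp$-module $E^N$ are absolutely irreducible. Let $\tau_i(Z)$ be the trace of $Z$ on the $i$-th constituent. The common kernel of the $\tau_i$ is Galois stable, so it comes from an ideal $\fp'$ of $\fp$. This ideal contains $[\fp,\fp]$ and all nilpotent elements of $\fp$. Hence it contains every subalgebra of class $\cH$. The radical of $\fp'$ lies in the radical of $\fp$, so it acts on each constituent by scalars of trace zero. It therefore consists of nilpotent matrices, and $\fp'$ is of class $\cH$.

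Each $\tau_i(Z)$ is a sum of eigenvalues of $\Ad(g^{-1})Z$. So $\tau_i$ has operator norm at most $1$ at the finite places of $E$, and $O(1)$ at the infinite ones. Apply \eqref{eq:contraction} over $E$ at most $N$ times, and take $[E:F]$-th roots.
\end{proof}

\subsection{Reduction theory}

For $g\in\GL_N(\A)$, let $\lambda_1\le\dots\le\lambda_N$ be the successive minima of the function $\xi\mapsto\cont(g^{-1}\xi)$ on $F^N\setminus\{0\}$.

\begin{lemma}\label{lem:reduction}
We have $D^{-O(1)}\le|\det g|\,\lambda_1\cdots\lambda_N\le D^{O(1)}$. There is $\gamma\in\GL_N(F)$ such that the columns of $\gamma^{-1}$ attain the successive minima and $\gamma g=a\omega$, where
\[
a=\operatorname{diag}(a_1,\dots,a_N),\quad|a_i|=\lambda_i^{-1},\quad\|a\|\le\big(D\max(\lambda_N,\lambda_1^{-1})\big)^{O(1)},\quad\|\omega\|\le D^{O(1)}.
\]
If $g\in\SL_N(\A)$, then $\height([g])\le(D\lambda_N/\lambda_1)^{O(1)}$.
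\end{lemma}

\begin{proof}
The first claim is the adelic form of Minkowski's second theorem \cite[Thm.~3]{BV}, together with Hadamard's inequality. Let the columns $\xi_i$ of $\gamma^{-1}$ attain the minima, and choose ideles $a_i$ with $|a_i|_v^{-1}=\|g_v^{-1}\xi_i\|_v$. The columns of $\omega^{-1}=g^{-1}\gamma^{-1}a$ have norm one at every place, and $|\det\omega^{-1}|\ge D^{-O(1)}$. Cramer's rule gives $\|\omega\|\le D^{O(1)}$.

Let $t$ be an idele supported at one infinite place with $|ta_i|=D$. By Minkowski's first theorem there is $\alpha\in F^\times$ with $|\alpha|_v\le|ta_i|_v$ for all $v$. Then $\|ta_i/\alpha\|=D$, so $\|a_i/\alpha\|\le D^2\max(\lambda_i,\lambda_i^{-1})$. Replace $\xi_i$ by $\alpha\xi_i$ and $a_i$ by $a_i/\alpha$. This gives the bound for $\|a\|$. For the last claim, divide one row of $\gamma$ by $\det\gamma=\det(a\omega)$.
\end{proof}

\subsection{Good places}

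\begin{lemma}\label{lem:models}
Let $\bL$ be of class $\cH$, with $D,\height(\bL)\le T$. There are a Levi decomposition $\tL=\bS\ltimes\bU$ and a $T$-thin set $\Sigma_\bL$ with the following properties. The set $\Sigma_\bL$ contains the ramified places and the places of residue characteristic at most a large constant $p_0(N)$. For every finite $v\notin\Sigma_\bL$:
\begin{enumerate}[\rm(a)]
\item $\tL\to\SL_N$ extends to a homomorphism $\mathscr S\ltimes\mathscr U\to\SL_N$ of smooth group schemes over $\fo_v$. Here $\mathscr S$ is semisimple and simply connected, $\mathscr U$ is an affine space, and the Lie algebra of $\mathscr S\ltimes\mathscr U$ is mapped isomorphically onto $\fl_v[0]$.
\item $\fl_v[0]$ has an $\fo_v$-basis of nilpotent matrices.
\end{enumerate}
\end{lemma}

\begin{proof}
The subalgebras whose radical consists of nilpotent matrices form a constructible subset $\mathcal Z$ of a union of Grassmannians over $\Q$. Let $\eta$ be a scheme-theoretic point of $\mathcal Z$. The corresponding group over the residue field of $\eta$ has a Levi decomposition. Its simply connected cover and the map to $\SL_N$ spread out over a finitely generated $\Z$-algebra $\mathcal R$, whose generic fibre is a dense open subset of the closure of $\eta$. After localizing $\mathcal R$, the Levi factor is a simply connected semisimple group scheme \cite[\S3.1]{Conrad}, the radical is an affine space, and the Lie algebra is identified with the tautological direct summand of $\gl_N(\mathcal R)$. By Noetherian induction, finitely many such families cover $\mathcal Z$. They depend only on $N$.

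Thus $\tL$ arises from one of these families by a homomorphism $\mathcal R\to F$. By Lemma~\ref{lem:heights}, fixed generators of $\mathcal R$ are sent to numbers of height at most $T^{O(1)}$. These are integral outside a $T$-thin set. The ramified places and the places above primes $p\le p_0$ form a $D$-thin set. This proves (a).

The $\fo_v$-span of the nilpotent elements of $\fl_v[0]$ is stable under $\Ad\exp(tZ)$ for each such element $Z$ and each $t\in\Z$. Since the residue characteristic is large, it is stable under $\ad Z$, and so it is a Lie subalgebra. It contains $\Lie\mathscr U$. By Lang's theorem $\mathscr S$ has a pair of opposite Borel subgroups, and the span contains the Lie algebras of their unipotent radicals. These generate $\Lie\mathscr S$. So the span is $\fl_v[0]$, and (b) follows from Nakayama's lemma.
\end{proof}

\subsection{Volumes and a Sobolev inequality}

Let $\tam$ be the Tamagawa measure on $\tL(\A)$. The Tamagawa number of $\tL$ is one \cite{Kottwitz,Chernousov}, so $\tam$ induces the probability measure on $[\tL]$. Let $K_\bL<\tL(\A_f)$ be the group of elements with integral image. Fix a small $\epsilon_0=\epsilon_0(N)\le1$. For $0<\epsilon\le1$ put
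\[
\Omega_\bL(\epsilon)=K_\bL\times\prod_{v\mid\infty}\exp\{Z\in\fl_v:|Z|\le\epsilon\epsilon_0\},\qquad\Omega_\bL=\Omega_\bL(1).
\]
These sets are symmetric. We omit the subscript when $\bL=\bG$.

\begin{lemma}\label{lem:volume}
Let $\bL$ be of class $\cH$, with $D,\height(\bL)\le T$.
\begin{enumerate}[\rm(a)]
\item We have $\tam(\Omega_\bL)\ge T^{-O(1)}$ and $\tam\{\omega:\|\omega\|\le R\}\le(DR)^{O(1)}$.
\item For $x\in[\tL]$, the fibres of the map $\Omega_\bL\to x\Omega_\bL$ have at most $(D\height(x))^{O(1)}$ elements.
\item There is a set of at most $D^{O(1)}$ operators $\cD$, of the kind occurring in the definition of $\cS_{N^2}$, such that every function $\psi$ on $\tL(\A)$ satisfies
\[
|\psi(x)|^2\le(T\lev(\psi))^{O(1)}\sum_\cD\int_{x\Omega_\bL}|\cD\psi|^2\de\tam .
\]
For functions on $[\tL]$ the same holds with an extra factor $\height(x)^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
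The kernel of $\tL\to\bL$ has order $n_0=O(1)$, so (b) follows from \eqref{eq:count}. For the same reason, the set $\{\|\omega\|\le R\}$ maps to $[\tL]$ with fibres of size at most $(DR)^{O(1)}$. This gives the upper bound in (a).

For the lower bound, let $n=\dim\bL$. Write $\tam=|\disc F|^{-n/2}\prod_v\tam_v$, using the invariant form dual to $\xi_\fl$. Let $\nu_v$ be $\|\xi_\fl\|_v$ times the measure of the $v$-component of $\Omega_\bL$. We must show that $\prod_v\nu_v\ge T^{-O(1)}$. At the infinite places $\nu_v\gg1$. At a finite place $v\notin\Sigma_\bL$, Lemma~\ref{lem:models} and the formula for the order of a finite semisimple group give $\nu_v\ge(1-q_v^{-2})^N$. The product of these factors is at least $\zeta(2)^{-Nd}$.

Finally, let $v\in\Sigma_\bL$ lie above $p$, with ramification index $e_v$. The image of $\tL(F_v)$ contains all $n_0$-th powers in $\bL(F_v)$, and hence contains $\exp(n_0p^2\fl_v[0])$. The exponential map preserves measure on this lattice, so $\nu_v\ge|n_0p^2|_v^n$. It remains to note that
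\[
\prod_{v\in\Sigma_\bL}q_v^{e_v}\le|\disc F|\prod_{v\in\Sigma_\bL}q_v\le T^{O(1)}.
\]

For (c), apply the Euclidean Sobolev inequality in exponential coordinates, at one infinite place after another. The real dimension at each place is less than $2N^2$, so $N^2$ derivatives suffice. The constant at each place is $O(1)$, because the coordinate vector fields are related to the invariant ones by the series $(1-e^{-\ad Z})/\ad Z$. At the finite places, $\psi$ is invariant under a subgroup of $K_\bL$ of index at most $\lev(\psi)^{N^2}$. Now use (a) and (b).
\end{proof}

\subsection{Changing the base point}

\begin{lemma}\label{lem:base}
Let $\bM\subset\bG$ be of class $\cH$ and let $g\in\tG(\A)$. Let $R\ge D$, and suppose that $g_0=\gamma mg$ satisfies $\|g_0\|\le R$, where $m\in\tM(\A)$ and $\gamma\in\SL_N(F)$. Denote conjugation by $\gamma$ by a prime, and put $g'=\gamma m^{-1}\gamma^{-1}\in\tM'(\A)$. Consider
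\[
\pi\colon[\tM']\to X,\qquad\pi(x)=(\gamma^{-1}x\gamma)\,mg.
\]
Then for $\bH\subset\bM$ of class $\cH$, the map $\pi$ sends the measure on $Y_{\bH',g'}$ to the measure on $Y_{\bH,g}$. For $V\subset\fm$, the numbers $\cpl(V',g')$ and $\cpl(V,g)$ agree up to a factor $R^{O(1)}$. Moreover,
\[
\lev(f\circ\pi)\le R^2\lev(f),\qquad\cS_j(f\circ\pi)\le R^{O(j)}\cS_j(f).
\]
\end{lemma}

\begin{proof}
We have $\pi(\gamma h\gamma^{-1}g')=hg$ and $\cpl(V,g)=\cpl(V',\gamma g)=\cpl(V',g'g_0)$. The map $\pi$ turns right translation by $k$ into right translation by an element whose image is $g_0^{-1}kg_0$.
\end{proof}

\section{Outline of the proof}

Put $k_0=N^2+2$. Most of the work goes into the following version of Theorem~\ref{thm:main}, in which a logarithm of $\cpl(Y)$ is lost.

\begin{proposition}\label{prop:log}
There are $C,c>0$ such that, in the setting of Theorem~\ref{thm:main}, the inequality
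\[
\mcpl(Y)\ge\big(D\cpl(X)\lev(f)\log(3+\cpl(Y))\big)^C
\]
implies $|\mu_Y(f)-\mu_X(f)|\le\mcpl(Y)^{-c}\cS_{k_0}(f)$.
\end{proposition}

\subsection{Standing assumptions}\label{sec:standing}

In \S\ref{sec:proofs} we reduce Proposition~\ref{prop:log} to the following situation. We have $g=e$, and we write $\mu=\mu_Y$. There are parameters $\Theta^C\le B\le T$, where $C$ is as large as the arguments below require, such that:
\begin{enumerate}[\rm(S1)]
\item $D,\height(\bG),\log T\le\Theta$, and $\height(\bH)\le T$.
\item Every proper subalgebra of $\fg$ containing $\fh$ has height at least $B$.
\item The set $Y_0$ of points $y\in Y$ that have a representative $\omega_y\in\tG(\A)$ with $\|\omega_y\|\le\Theta$ satisfies $\mu(Y_0)\ge\Theta^{-1}$.
\end{enumerate}
We choose $\omega_y$ measurably. A \emph{test function} is a function $f$ on $X$ with $\lev(f)\le\Theta$ and $\cS_{k_0}(f)\le1$.

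\subsection{Strategy}

For $y\in Y_0$, write $\omega_y=\gamma_yh_y$ with $\gamma_y\in\tG(F)$ and $h_y\in\tH(\A)$, and put $\fh_y=\Ad(\gamma_y)\fh$. This is the acting Lie algebra as seen from $y$. It is determined by
\begin{equation}\label{eq:hy}
\fh_y\otimes\A=\Ad(\omega_y)(\fh\otimes\A),
\end{equation}
and it has height at most $T^{O(1)}$. It lies in the ideal $\fn$ of $\fg$ generated by $\fh$. The first step, which replaces a closing lemma, says that $\fh_y$ varies as much as possible.

\begin{proposition}\label{prop:span}
There is $c>0$ such that, under the standing assumptions, every $E\subset Y_0$ with $\mu(E)\ge B^{-c}$ satisfies $\sum_{y\in E}\fh_y=\fn$.
\end{proposition}

The second step is an ergodic theorem at a finite place $v$. For unipotent groups no single place gives a rate. However, a non-zero frequency is divisible by only a few places, so there is a rate on average over $v$. Two generic points that are close at $v$ then make $\mu$ almost invariant under their displacement. We use this displacement at a different place $w$, and obtain the following.

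\begin{proposition}\label{prop:inv}
There is $\kappa>0$ such that the following holds under the standing assumptions. Let $f$ be a test function. For every $w$ outside a $T$-thin set, $\fn_w[0]$ has a basis $Z_1,\dots,Z_n$ of nilpotent matrices such that
\[
|\mu(u\omega f)-\mu(\omega f)|\le B^{-\kappa}
\]
whenever $u\in\exp(F_wZ_j)$ for some $j$, $\omega\in\tG(\A)$, and $\|\omega\|,\|u\omega\|\le B^\kappa$.
\end{proposition}

The third step, in \S\ref{sec:equi}, shows that $\mu$ is close to the period of the normal subgroup with Lie algebra $\fn$. Fourier analysis then compares this period with $\mu_X$.

Several ideas here come from earlier work. Obtaining invariance from nearby generic points goes back to Ratner, and was made effective in \cite{EMV,EMMV,Wieser,ELMW}. The observation that only logarithmically many places are bad is central to \cite{EMMV}. We remove the logarithm by the induction over intermediate periods of \cite[\S10]{ELMW}. The proof of Proposition~\ref{prop:span} extracts a subgroup of small height from lattice elements of small height, as does the closing lemma of \cite{closing}. The main difference from \cite{ELMW} is that $w$ is chosen after the algebras $\fh_y$. Their integral points at $w$ then span $\fn_w[0]$, so the effective generation theorem of \cite{ELMW} is not needed.

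\section{An avoidance principle}\label{sec:avoid}

In the first two subsections, $\bH\subset\bG$ and $g\in\tG(\A)$ are arbitrary.

\subsection{Moving lines}

Fix an exterior power $\mathcal V$ of $F^N$ or of $\gl_N(F)$. Let $y=[x]\in Y$ with $x\in\tH(\A)g$. A \emph{line at $y$} is a set $\ell=x^{-1}F\xi\subset\mathcal V\otimes\A$ with $0\ne\xi\in\mathcal V$. All its non-zero elements have the same content $\cont(\ell)$. We say that $\ell$ \emph{moves} if $\fh\xi\ne0$. Equivalently, $\ell$ is not annihilated by $\Ad(g^{-1})(\fh\otimes\A)$.

\begin{lemma}\label{lem:avoid}
There is $C$ with the following property. Let $T\ge\max(D,\cpl(Y))$ and $P\ge(D+\log T)^C$. Let $E\subset Y$ be measurable. For $y\in E$ let $\ell_y$ be a moving line at $y$, depending measurably on $y$. Assume that
\begin{enumerate}[\rm(i)]
\item $\height(y)\le T$, $\cont(\ell_y)\le T$ and $\cont(\ell_{y'})<P\,\cont(\ell_y)$ for all $y,y'\in E$;
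\item $\ell_{yu}=u^{-1}\ell_y$ whenever $y,yu\in E$, where $u\in g_v^{-1}\tH(F_v)g_v$ for a finite place $v$ and $\|u\|\le P^{6N}$.
\end{enumerate}
Then $\mu_Y(E)\ll P^{-1}$.
\end{lemma}

\begin{proof}
Put $\fh^g_v=\Ad(g_v^{-1})\fh_v$. Let $y=[x]\in E$ and $\ell_y=x^{-1}F\xi$ as above, and choose $\gamma\in\SL_N(F)$ with $\|\gamma x\|\le T$. Then $\Ad(\gamma)\fh$ and $F\gamma\xi$ have height at most $T^{O(1)}$. The element $(\gamma x)^{-1}$ carries them to $\fh_v^g$ and $\ell_y$, and it is integral outside a $T$-thin set. By Lemmas~\ref{lem:heights} and~\ref{lem:models}, the following holds for $v$ outside a $T$-thin set depending on $y$. The residue characteristic is large, the lattice $\fh^g_v[0]$ has a nilpotent basis, and some $Z\in\fh_v^g[0]$ satisfies
\begin{equation}\label{eq:moves}
\|Z\zeta_v\|_v=\|\zeta_v\|_v\qquad\text{for }\zeta\in\ell_y .
\end{equation}
By Lemma~\ref{lem:places}, some $v\in\cP(P)$ works for at least half of $E$. Fix a nilpotent basis at this place. One of its members $Z$ satisfies \eqref{eq:moves} on a set $E'\subset E$ with $\mu_Y(E')\ge\mu_Y(E)/2N^2$.

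The elements $u(t)=\exp(\varpi^{-1}tZ)$, $t\in\fo_v$, form a compact group preserving $\mu_Y$, and $\|u(t)\|\le q_v^N\le P^{6N}$. Let $y\in E'$ and $0\ne\zeta\in\ell_y$. The polynomial $t\mapsto u(t)^{-1}\zeta_v$ has degree $O(1)$, and its linear coefficient has norm $q_v\|\zeta_v\|_v$. Hence $\cont(u(t)^{-1}\ell_y)\ge q_v\cont(\ell_y)$ for all $t$ outside $O(1)$ residue classes modulo $\varpi$. For such $t$, conditions (i) and (ii) force $yu(t)\notin E$. So $E'$ has relative measure $O(q_v^{-1})$ in every orbit of this compact group, and $\mu_Y(E')\ll q_v^{-1}$.
\end{proof}

\subsection{Non-divergence}

We apply Lemma~\ref{lem:avoid} to a canonical destabilizing subspace. For a related use of such subspaces, see \cite{Saxce}.

\begin{proposition}\label{prop:nondiv}
There are $C,c>0$ with the following property. Suppose that $D$, $\height(\bG)$ and $\log(3+\cpl(Y))$ are at most $\Theta$, and that either $\bH=\bG$ or $\mcpl(Y)\ge\Theta^C$. Then
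\[
\mu_Y\{y:\height(y)\ge R\}\le R^{-c}\qquad\text{for all }R\ge\Theta^C .
\]
\end{proposition}

\begin{proof}
It suffices to prove such a bound for $E=\{y:R\le\height(y)<R^2\}$, and to sum over $R,R^2,R^4,\dots$. Let $y=[x]\in E$ with $x\in\tH(\A)g$. By Lemma~\ref{lem:reduction}, the successive minima of $x$ satisfy $\lambda_{i+1}\ge R^{c_1}\lambda_i$ for some $i$, where $c_1=c_1(N)>0$. The vectors $\xi\in F^N$ with $\cont(x^{-1}\xi)<\lambda_{i+1}$ span a subspace $W$ of dimension $i$. Put $\ell_y=x^{-1}\bigwedge^iW$. Since $\height(y)<R^2$ and $\lambda_1\cdots\lambda_N\le D^{O(1)}$,
\begin{equation}\label{eq:small}
R^{-O(1)}\le\cont(\ell_y)\le D^{O(1)}\lambda_1\cdots\lambda_i\le D^{O(1)}R^{-c_1/N}<1 .
\end{equation}

We claim that $\ell_y$ moves. If not, the stabilizer $\fp$ of $W$ in $\fg$ contains $\fh$. It is proper: otherwise $\bG$ fixes $\bigwedge^iW$ pointwise, and $\cont(\ell_y)\ge1$ contradicts \eqref{eq:small}. Write $\gamma x=a\omega$ as in Lemma~\ref{lem:reduction}. Then $\Ad(\gamma)\fp$ is cut out in $\Ad(\gamma)\fg$ by the matrix entries $\tau(Z)=Z_{jl}$ with $j>i\ge l$. These satisfy $\|\tau\|_a\le|a_j/a_l|=\lambda_l/\lambda_j\le1$. By \eqref{eq:nochar} and \eqref{eq:contraction},
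\[
\cpl(\fp,g)=\cpl(\fp,x)\le D^{O(1)}\cpl(\fg,x)=D^{O(1)}\height(\bG).
\]
In view of Lemma~\ref{lem:core}, this contradicts the hypothesis. The claim follows.

Let $P=R^{c_1/13N}$. By \eqref{eq:small} we can split $E$ into $O(1)$ pieces, on each of which $i$ is constant and $\cont(\ell_y)$ varies by a factor less than $P$. An element $u$ as in Lemma~\ref{lem:avoid}(ii) changes all contents on $F^N$ by a factor at most $\|u\|$, and $\|u\|^2<R^{c_1}$. So $x$ and $xu$ give the same subspace $W$. Thus Lemma~\ref{lem:avoid} applies to each piece, with $T=R^2+\cpl(Y)$, and gives $\mu_Y(E)\ll P^{-1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:span}}

Suppose that $V_0=\sum_{y\in E}\fh_y$ is a proper subspace of $\fn$. For $V\subset V_0$ put $Y(V)=\{y\in Y_0:\fh_y\subset V\}$. We shall choose a large constant $K$ first, and then $c$ small in terms of $K$. Let $V\subset V_0$ have minimal dimension subject to
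\[
\mu(Y(V))\ge Q^{-1},\qquad\text{where }Q=B^{cK^{\dim V_0-\dim V}} .
\]
Then $\mu(Y(V'))<Q^{-K}$ for every proper subspace $V'\subsetneq V$. By the standing assumptions, $Q$ exceeds any fixed power of $\Theta$.

Put $P=Q^2$ and $\Gamma=\{\gamma\in\bG(F):\|\gamma\|\le P^{7N}\}$. By \eqref{eq:count}, $\#\Gamma\le Q^{O(1)}$. Let $\Gamma_0\subset\Gamma$ consist of the elements that normalize $V$. If $K$ is large enough, then
\[
E'=Y(V)\setminus\bigcup_{\gamma\in\Gamma\setminus\Gamma_0}Y\big(V\cap\Ad(\gamma^{-1})V\big)
\]
has measure at least $1/(2Q)$.

The vector $\xi_V\in\bigwedge^{\dim V}\gl_N(F)$ is an eigenvector of every $\gamma\in\Gamma_0$. Let $W$ be the intersection of the corresponding eigenspaces. It is the intersection of $O(1)$ of them, so it has a basis of vectors of height at most $Q^{O(1)}$. Now $V$ contains a conjugate of $\fh$ and is smaller than $\fn$, so it is not an ideal of $\fg$. Hence $\fg\xi_V\ne0$. As $\xi_V\in W$, one of the basis vectors $\xi$ of $W$ has $\fg\xi\ne0$.

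The annihilator $\fp$ of $\xi$ is a proper subalgebra of $\fg$ of height at most $Q^{O(1)}$. It contains no $\fh_y$. Indeed, otherwise $\Ad(\gamma_y^{-1})\fp\supset\fh$, and by \eqref{eq:nochar}
\[
\height(\Ad(\gamma_y^{-1})\fp)=\cpl(\Ad(\gamma_y^{-1})\fp,h_y)=\cpl(\fp,\omega_y)\le Q^{O(1)}<B
\]
if $c$ is small. This contradicts (S2). So $\ell_y=\omega_y^{-1}F\xi$ is a moving line at $y$ for every $y\in E'$. Its content equals $\height(\xi)$ up to a factor $\Theta^{O(1)}$, which gives condition (i) of Lemma~\ref{lem:avoid}.

To check (ii), let $y,yu\in E'$ with $u\in\tH(F_v)$ and $\|u\|\le P^{6N}$. Then $\omega_{yu}=\gamma\omega_yu$, where $\gamma\in\tG(F)$ has image in $\Gamma$. By \eqref{eq:hy} we have $\fh_{yu}=\Ad(\gamma)\fh_y$, so $\fh_y\subset V\cap\Ad(\gamma^{-1})V$. By the definition of $E'$, the image of $\gamma$ lies in $\Gamma_0$. Hence $\gamma F\xi=F\xi$, and $\ell_{yu}=u^{-1}\ell_y$.

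Lemma~\ref{lem:avoid} now gives $1/(2Q)\le\mu(E')\ll Q^{-2}$, which is false. \qed

\section{An effective ergodic theorem}\label{sec:ergodic}

\subsection{Unipotent groups}

Let $\bL$ be of class $\cH$ and let $\bU\lhd\bL$ be unipotent. For a function $\phi$ on $[\tL]$ put
\[
\phi^\bU(x)=\int_{[\bU]}\phi(ux)\de u .
\]
This is a $\bU(\A)$-invariant function on $[\tL]$, and $\phi\mapsto\phi^\bU$ commutes with right translations. Let $\fu=\fu_1\supset\fu_2\supset\cdots$ be the lower central series, with corresponding groups $\bU_j$. For a finite place $v$ define
\[
\Av_{v,j}\phi(x)=\int_{\fu_{j,v}[0]}\phi\big(x\exp(\varpi^{-1}Z)\big)\de Z,\qquad\Av_v=\Av_{v,1}\cdots\Av_{v,N},
\]
where the integral is taken against the Haar probability measure. These operators commute with $K_\bL$ and with translations at all other places.

\begin{lemma}\label{lem:unip}
Suppose that $D,\height(\bU),\lev(\phi)\le T$. Then
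\[
\sum_{v\nmid\infty}\ \int_{\{x\in[\tL]:\,\height(x)\le T\}}|\Av_v\phi-\phi^\bU|^2\ll(\log T)\,\|\phi\|_{C^1}^2 .
\]
\end{lemma}

\begin{proof}
The measure on $[\tL]$ is an average of the invariant probability measures on the orbits $[\bU]x$. So it suffices to bound the sum of the squared $L^2$-norms on one orbit $[\bU]x$ with $\height([x])\le T$. Each $\Av_{v,j}$ is a contraction on this $L^2$-space, and
\[
\Av_v\phi-\phi^\bU=\sum_j\Av_{v,1}\cdots\Av_{v,j-1}\big(\Av_{v,j}\phi^{\bU_{j+1}}-\phi^{\bU_j}\big).
\]
We therefore fix $j$ and estimate the term in brackets.

Let $\mathsf e$ be the standard character of $F\backslash\A$. Since $\bU_j/\bU_{j+1}$ is central in $\bU/\bU_{j+1}$, there is an orthogonal expansion $\phi^{\bU_{j+1}}=\sum_\beta\phi_\beta$ on the orbit. Here $\beta$ runs over the $F$-linear forms on $\fu_j/\fu_{j+1}$, and $\phi_0=\phi^{\bU_j}$. Right translation by $\exp Z$, for $Z\in\fu_j\otimes\A$, multiplies $\phi_\beta$ by $\mathsf e(\beta(\Ad(x)Z))$.

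Fix $\beta\ne0$ with $\phi_\beta\ne0$, and let $r_v$ be the operator norm of $\beta\circ\Ad(x_v)$ on $\fu_{j,v}$. We make three observations.

First, $\cpl(\fu_j,x)=\height(\fu_j)\le T^{O(1)}$ and $\height([x])\le T$. So $\fu_j$ has a basis of vectors $Z$ with $\cont(\Ad(x^{-1})Z)\le T^{O(1)}$. For one of them $\beta(Z)\in F^\times$, and the product formula gives $\prod_vr_v\ge T^{-O(1)}$.

Second, let $\fq$ be the ideal defining the level of $\phi$, and let $\mathfrak d$ be the different of $F$. The function $\phi_\beta$ is invariant under $\exp(N!\,\fq\,\fu_{j,v}[0])$. Hence at every finite place
\begin{equation}\label{eq:level}
r_v\le b_v:=|N!\,\fq\,\mathfrak d|_v^{-1},\qquad\text{and}\qquad\prod_{v\nmid\infty}b_v\le D^{O(1)}\lev(\phi).
\end{equation}

Third, $\Av_{v,j}\phi_\beta$ equals $\phi_\beta$ if $r_v\le q_v^{-1}|\mathfrak d|_v^{-1}$, and is zero otherwise. In the former case $r_v\le b_v/2$.

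Let $n(\beta)$ be the number of places with $\Av_{v,j}\phi_\beta\ne0$. The three observations give $2^{n(\beta)}\le T^{O(1)}\prod_{v\mid\infty}r_v$. Therefore
\[
n(\beta)\ll\log T+\sum_{v\mid\infty}r_v^{2/[F_v:\R]}.
\]
For each $v\mid\infty$, Parseval's identity for the derivatives along $\fu_{j,v}$ shows that $\sum_\beta r_v^{2/[F_v:\R]}\|\phi_\beta\|_2^2\ll\|\phi\|_{C^1}^2$. Since $d\ll\log T$, we conclude that
\[
\sum_{v\nmid\infty}\big\|\Av_{v,j}\phi^{\bU_{j+1}}-\phi^{\bU_j}\big\|_2^2=\sum_{\beta\ne0}n(\beta)\|\phi_\beta\|_2^2\ll(\log T)\|\phi\|^2_{C^1}.\qedhere
\]
\end{proof}

\subsection{Spectral input}

We use property $(\tau)$ in the following form; see \cite{Clozel}, \cite[\S3]{GMO} and \cite[\S4]{EMMV}.

\begin{theorem}\label{thm:tau}
There is $p=p(N)<\infty$ with the following property. Let $E$ be a number field, and let $\bS'$ be a simply connected absolutely almost simple $E$-group of dimension at most $N^2$. Let $w$ be a finite place at which $\bS'$ is unramified. Then the representation of $\bS'(E_w)$ on the functions of mean zero in $L^2(\bS'(E)\backslash\bS'(\A_E))$ is strongly $L^p$.
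\end{theorem}

The exponent does not depend on $E$, because the local majorants for matrix coefficients in \cite[\S3]{GMO} are attached to the local group alone. They come from \cite{Oh} in relative rank at least two, and from \cite{Clozel} in relative rank one.

Let $\tL=\bS\ltimes\bU$ and $v\notin\Sigma_\bL$ be as in Lemma~\ref{lem:models}. Let $\Pi_v$ denote the average over $\exp(\varpi\fs_v[0])$, the first congruence subgroup of $\mathscr S(\fo_v)$.

\begin{lemma}\label{lem:gap}
Let $Z_1,\dots,Z_n$ be a nilpotent basis of $\fl_v[0]$, and let $m\ge1$. There is an element $s=\exp(t_1Z_1)\cdots\exp(t_nZ_n)$ with $|t_j|_v\le q_v^{O(m)}$ whose projection $\bar s\in\bS(F_v)$ satisfies $\|\Pi_v\bar s\,\Pi_v\|\le q_v^{-m}$ on $L_0^2([\bS])$.
\end{lemma}

\begin{proof}
Write $\bS=\prod_i\bS_i$ with each $\bS_i$ almost simple over $F$, and $\mathscr S=\prod_i\mathscr S_i$ accordingly. Each $\bS_i$ is a restriction of scalars of a group as in Theorem~\ref{thm:tau}. Apply the estimate of Cowling, Haagerup and Howe \cite{CHH} at the place above $v$ where $s_i\in\bS_i(F_v)$ is largest, and use Macdonald's formula for the Harish-Chandra function. This gives
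\[
\|\Pi_vs_i\Pi_v\|\le q_v^{O(1)}\|\Ad s_i\|_v^{-c}\qquad\text{on }L^2_0([\bS_i]),
\]
where the last norm refers to the lattice $\Lie\mathscr S_i$. The space $L_0^2([\bS])$ is an orthogonal sum of tensor products, each with some factor $L_0^2([\bS_i])$. So it suffices, given $k\ge1$, to find $t_j\in\varpi^{-k}\fo_v$ with $\|\Ad\bar s_i\|_v\ge q_v^k$ for all $i$.

Write $t_j=\varpi^{-k}x_j$. The entries of $\Ad\bar s_i$ are polynomials in $x$ of degree $O(1)$. The images of the $Z_j$ span $\Lie\mathscr S_i$, which is not abelian modulo $\varpi$. So for each $i$, some entry has a linear coefficient of absolute value $q_v^k$. As $q_v>p_0$, there is $x\in\fo_v^n$ at which each of these $O(1)$ polynomials is as large as its largest coefficient.
\end{proof}

\subsection{The ergodic theorem}

We return to the standing assumptions.

\begin{proposition}\label{prop:ergodic}
For each finite $v\notin\Sigma_\bH$ there is an operator $\sigma_v$, which is an average of translations by elements of $\tH(F_v)$ of norm at most $q_v^{O(1)}$, such that every $\phi$ on $X$ of level at most $T$ satisfies
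\[
\sum_{v\notin\Sigma_\bH,\ q_v\le T}\ \int_{Y_0}|\sigma_v\phi-\mu(\phi)|^2\de\mu\ll\Theta\,\|\phi\|_{C^1}^2 .
\]
\end{proposition}

\begin{proof}
Write $\tH=\bS\ltimes\bU$, and pull $\phi$ back to $[\tH]$. Take $s_v$ from Lemma~\ref{lem:gap} with $m=1$, and put $\sigma_v=\Pi_vs_v\Av_v$. The $O(\log T)$ places dividing the level are estimated trivially. At the other places,
\[
\sigma_v\phi-\mu(\phi)=\Pi_vs_v(\Av_v\phi-\phi^\bU)+\Pi_vs_v\Pi_v(\phi^\bU-\mu(\phi)).
\]
The second term has $L^2$-norm at most $q_v^{-1}\|\phi\|_\infty$, and $\sum_vq_v^{-2}\ll d\ll\Theta$. The translations occurring in $\Pi_vs_v$ preserve the measure and move $Y_0$ into the set of points of height at most $T^{O(1)}$. So the first term is controlled by Lemma~\ref{lem:unip}, with a fixed power of $T$ in place of $T$.
\end{proof}

\section{Attaining almost invariance}

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
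Put $R=B^\kappa$ and $P=R^K$. We choose $K$ large first, and then $\kappa$ small.

\emph{Generic points.} For $y\in Y_0$ and $v\notin\Sigma_\bH$ let
\[
\Delta_v(y)=\sup_{\omega\in\tG(\A),\ \|\omega\|\le R^2}\big|\sigma_v(\omega f)(y)-\mu(\omega f)\big|.
\]
As a function of $\omega$, the expression inside the absolute value has level at most $\Theta$. Applying an operator $\cD$ to it replaces $f$ by $\cD f$. By Lemma~\ref{lem:volume}(c),
\[
\Delta_v(y)^2\le\Theta^{O(1)}\sum_\cD\int_{\|\omega\|\le R^3}\big|\sigma_v(\omega\cD f)(y)-\mu(\omega\cD f)\big|^2\de\tam(\omega).
\]
The functions $\omega\cD f$ have level and $C^1$-norm at most $R^{O(1)}\le T$. So Proposition~\ref{prop:ergodic} and Lemma~\ref{lem:volume}(a) give
\[
\sum_{v\in\cP(P)\setminus\Sigma_\bH}\int_{Y_0}\Delta_v^2\de\mu\le R^{O(1)},
\]
with an exponent independent of $K$. The sum has at least $P/2$ terms. If $K$ is large, one of them is at most $R^{-6}$. Fix this place $v$. Then $\Delta_v\le R^{-2}$ on a subset of $Y_0$ of measure at least $\Theta^{-1}-R^{-2}\ge1/(2\Theta)$.

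Choose $r=O(1)$ so that $u^{-1}bu$ is integral whenever $u$ occurs in $\sigma_v$ and $b\equiv1$ modulo $\varpi_v^r$. As $q_v>\Theta$, all $\omega_y$ are integral at $v$. By the pigeonhole principle, there is $E\subset Y_0$ with $\mu(E)\ge P^{-O(1)}$ on which $\Delta_v\le R^{-2}$ and on which $\omega_y$ is constant modulo $\varpi_v^r$.

\emph{Comparing two points.} Let $y,y'\in E$, and put $b=\omega_y^{-1}\omega_{y'}$. Then $y'=yb$ and $\|b\|\le\Theta^{O(1)}$. If $u$ occurs in $\sigma_v$, then
\[
y'u=yub\cdot(b^{-1}u^{-1}bu),
\]
and the last factor is an integral element of $\tG(F_v)$. Let $\|\omega\|\le R$. Then $\|b^{-1}\omega\|\le R^2<q_v$, so $b^{-1}\omega f$ is invariant under the integral elements of $\tG(F_v)$. It follows that
\[
\sigma_v(b^{-1}\omega f)(y')=\sigma_v(\omega f)(y).
\]
Since $\Delta_v\le R^{-2}$ at both points, $|\mu(b^{-1}\omega f)-\mu(\omega f)|\le2R^{-2}$.

Now let $u\in b\tH(\A)b^{-1}$. As $\mu$ is $\tH(\A)$-invariant, $\mu(b^{-1}u\omega f)=\mu(b^{-1}\omega f)$. Applying the last estimate to $\omega$ and to $u\omega$, we get
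\begin{equation}\label{eq:inv}
|\mu(u\omega f)-\mu(\omega f)|\le4R^{-2}\le R^{-1}\qquad\text{if }\|\omega\|,\|u\omega\|\le R .
\end{equation}

\emph{The second place.} If $\kappa$ is small, Proposition~\ref{prop:span} applies to $E$. So there are at most $N^2$ points $y_1,y_2,\ldots\in E$ with $\sum_i\fh_{y_i}=\fn$. Put $b_i=\omega_{y_1}^{-1}\omega_{y_i}$. For $w$ outside a $T$-thin set, we have $w\notin\Sigma_\bH$, the $\omega_{y_i}$ are integral at $w$, and $\sum_i\fh_{y_i,w}[0]=\fn_w[0]$ by \eqref{eq:saturated}. Since $\fn$ is an ideal, \eqref{eq:hy} gives
\[
\sum_i\Ad(b_{i,w})\fh_w[0]=\Ad(\omega_{y_1,w}^{-1})\fn_w[0]=\fn_w[0].
\]
By Lemma~\ref{lem:models}(b), each summand is spanned by nilpotent matrices. Choose the basis $Z_1,\dots,Z_n$ among these. Each group $\exp(F_wZ_j)$ lies in some $b_i\tH(\A)b_i^{-1}$, so \eqref{eq:inv} proves the proposition.
\end{proof}

\section{From almost invariance to equidistribution}\label{sec:equi}

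In this section we prove the following.

\begin{proposition}\label{prop:standing}
There is $c>0$ such that, under the standing assumptions, $|\mu(f)-\mu_X(f)|\le B^{-c}$ for every test function $f$.
\end{proposition}

\subsection{The normal closure}

Let $\bN\lhd\bG$ be the connected group with Lie algebra $\fn$. It is of class $\cH$. Write $\tN=\bS\ltimes\bR$ as in Lemma~\ref{lem:models}, and let $\bU\lhd\bG$ be the unipotent group with Lie algebra $\fu=[\fn,\fr]$. The algebras $\fn$, $\fr$ and $\fu$ have height at most $T^{O(1)}$.

Let $\bR'$ be the radical of $\bG$. Only finitely many ideals of $\fg$ contain $\fr'$, so $\height(\fn+\fr')\le\Theta^{O(1)}$ by Lemma~\ref{lem:heights}. By (S2) we have $\fn+\fr'=\fg$. Hence $\tG=\bS\ltimes\bR'$. Moreover $\fs+\fu=[\fn,\fn]$ is an ideal of $\fg$, so $[\fs,\fr']\subset\fu$. Therefore
\begin{equation}\label{eq:product}
\tG/\bU=\bS\times(\bR'/\bU),\qquad\tN/\bU=\bS\times(\bR/\bU),
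\end{equation}
and $\bR/\bU$ is a vector group.

Put $f_0=f$ and $f_1=f^\bU$. Let $f_2$ be the average of $f_1$ over the factor $[\bS]$ in \eqref{eq:product}, and put $f_3=f_2^\bR$. These are test functions, and they all have the same integral over $X$. Let $R=B^\delta$, where $\delta>0$ is chosen last. We shall show that $|\mu(f_i)-\mu(f_{i+1})|\ll R^{-c}$ for $i=0,1,2$, and then that $\mu(f_3)$ is close to $\mu_X(f)$. By Proposition~\ref{prop:nondiv}, every bounded function $\psi$ satisfies
\begin{equation}\label{eq:tail}
|\mu(\psi)|\le\sup_{\height(x)\le R}|\psi(x)|+R^{-c}\|\psi\|_\infty .
\end{equation}

\subsection{Reachable elements}

Fix $i$, and apply Proposition~\ref{prop:inv} to $f_i$. Enlarge the exceptional $T$-thin set so that it contains $\Sigma_\bN$ and the places dividing the level. By \eqref{eq:saturated} we may also assume that, outside this set,
\[
\fu_w[0]=\big[\fn_w[0],\fr_w[0]\big]\qquad\text{and}\qquad\fg_w[0]=\fn_w[0]+\fr'_w[0]=\fs_w[0]\oplus\fr'_w[0].
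\]
Call the remaining finite places \emph{admissible} for $f_i$. Let $w$ be admissible, with $q=q_w\le R^{O(1)}$.

Call $a\in\tG(F_w)$ \emph{reachable} if it is a word of length at most $q^{O(1)}$ in elements of the groups $\exp(F_wZ_j)$, all of whose terminal segments have norm at most $q^{O(1)}$. The exponents will not depend on $\delta$. A product of $O(1)$ reachable elements is reachable. If $\delta$ is small, then applying Proposition~\ref{prop:inv} one letter at a time gives
\begin{equation}\label{eq:reach}
|\mu(af_i)-\mu(f_i)|\le q^{O(1)}B^{-\kappa}\le R^{-1}\qquad\text{for every reachable }a .
\end{equation}

\begin{lemma}\label{lem:reach}
All elements of $\exp(\varpi\fn_w[0])$ and of $\exp(\varpi^{-1}\fu_w[0])$ are reachable.
\end{lemma}

\begin{proof}
The first claim is \eqref{eq:hensel}. For the second, let $J<\bR(F_w)$ be generated by the symmetric set of reachable elements
\[
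\exp(tZ_j)\exp(\varpi Z)\exp(-tZ_j),\qquad|t|_w\le q^2,\quad Z\in\fr_w[0].
\]
Each generator has the form $1+x$ with $\|x\|_w\le q^{O(1)}$. Any product of $N$ such matrices $x$ vanishes, because $\bR$ is unipotent. By the ultrametric inequality, all elements of $J$ have norm at most $q^{O(1)}$. Hence the subgroup $\exp(\varpi\fr_w[0])$ has index at most $q^{O(1)}$ in $J$, and every element of $J$ is a product of at most $q^{O(1)}$ generators. The partial products lie in $J$, so all elements of $J$ are reachable.

The group $J$ is compact and open in $\bR(F_w)$, and the residue characteristic exceeds $2N$. By Lazard's inversion of the Baker--Campbell--Hausdorff formula, $\log J$ is a $\Z_p$-module, where $w\mid p$. It contains $\exp(l\varpi^{-2}\ad Z_j)(\varpi Z)$ for $l=0,\dots,2N-1$. Inverting a Vandermonde matrix, we see that it contains the linear coefficient $\varpi^{-1}[Z_j,Z]$. These elements generate $\varpi^{-1}\fu_w[0]$ as an additive group.
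\end{proof}

\subsection{The two unipotent steps}

Let $(i,\bV)$ be $(0,\bU)$ or $(2,\bR)$, so that $f_{i+1}=f_i^\bV$. Let $\Av_w$ be the operators attached to $\bV\lhd\bG$ in \S\ref{sec:ergodic}. The function $\Av_wf_i-f_i^\bV$ has level at most $\Theta$, and its derivatives are $\Av_w\cD f_i-(\cD f_i)^\bV$. By Lemmas~\ref{lem:volume}(c) and~\ref{lem:unip},
\[
\sum_{w\nmid\infty}\ \sup_{\height(x)\le R}|\Av_wf_i(x)-f_{i+1}(x)|^2\le R^{O(1)}.
\]
By Lemma~\ref{lem:places} there is an admissible place $w$, with $q_w\le R^{O(1)}$, whose term is at most $R^{-2}$. By \eqref{eq:tail}, $|\mu(\Av_wf_i)-\mu(f_{i+1})|\ll R^{-c}$.

It remains to compare $\mu(\Av_wf_i)$ with $\mu(f_i)$. For $i=0$, the translations occurring in $\Av_w$ are reachable by Lemma~\ref{lem:reach}. For $i=2$, the group $\tN(F_w)$ acts on $f_2$ through the vector group $\bR/\bU$. Each translation occurring in $\Av_w$ has the same image there as a reachable element $\prod_j\exp(\varpi^{-1}t_jZ_j)$ with $t_j\in\fo_w$. In both cases \eqref{eq:reach} gives $|\mu(\Av_wf_i)-\mu(f_i)|\le R^{-1}$. Hence $|\mu(f_i)-\mu(f_{i+1})|\ll R^{-c}$.

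\subsection{The semisimple step}

Let $w\in\cP(R)$ be admissible for $f_1$. Apply Lemma~\ref{lem:gap} to $\bN$, to the basis $Z_1,\dots,Z_n$, and to a constant $m$ to be chosen. The translations occurring in $\Pi_ws\Pi_ws^{-1}$ are reachable, so
\[
|\mu(\Pi_ws\Pi_ws^{-1}f_1)-\mu(f_1)|\le R^{-1}.
\]
By \eqref{eq:product},
\[
\psi:=\Pi_ws\Pi_ws^{-1}f_1-f_2=\Pi_w\bar s\,\Pi_w\bar s^{-1}(f_1-f_2).
\]
The function $f_1-f_2$ and its derivatives have mean zero along $[\bS]$. Thus $\|\cD\psi\|_{L^2(X)}\le q^{-m}$ for the operators $\cD$ of Lemma~\ref{lem:volume}(c).

The function $\psi$ is invariant under $\exp(\varpi\fs_w[0])$. It is also invariant under $\exp(\varpi\fr'_w[0])$, since this group fixes $f_1-f_2$ and commutes with $\bS$ modulo $\bU$. By \eqref{eq:hensel} we have $\lev(\psi)\le q\Theta$, whatever the value of $m$. Lemma~\ref{lem:volume}(c) now gives $|\psi(x)|\le q^{O(1)-m}$ for $\height(x)\le R$. Choose $m=O(1)$ so that this is at most $R^{-1}$. By \eqref{eq:tail}, $|\mu(f_1)-\mu(f_2)|\ll R^{-c}$.

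\subsection{The nilpotent quotient}

The function $f_3$ is $\tN(\A)$-invariant and $\bH\subset\bN$, so $\mu(f_3)=f_3(e)$. We claim that every $\tN(\A)$-invariant function $\phi$ on $X$ with $\lev(\phi)\le\Theta$ and $\cS_2(\phi)\le1$ satisfies
\begin{equation}\label{eq:nil}
\|\phi-\mu_X(\phi)\|_{L^2(X)}\le B^{-c}.
\end{equation}
Applying this to the functions $\cD f_3$, and using Lemma~\ref{lem:volume}(c), we get $|f_3(e)-\mu_X(f)|\le\Theta^{O(1)}B^{-c}$. This will finish the proof of Proposition~\ref{prop:standing}.

Regard $\phi$ as a function on $[\bQ]$, where $\bQ=\tG/\tN$ is unipotent. Let $\fg=\fg_1\supset\fg_2\supset\cdots$ and $\bQ=\bQ_1\supset\bQ_2\supset\cdots$ be the lower central series. Then $\phi-\mu_X(\phi)$ is the sum of the $O(1)$ terms
\[
\phi^{\bQ_{j+1}}-\phi^{\bQ_j}=\sum_{\beta\ne0}\phi_\beta .
\]
Here $\beta$ runs over the linear forms on $\fg_j$ that vanish on $\fg_{j+1}+(\fn\cap\fg_j)$, and the expansion is as in the proof of Lemma~\ref{lem:unip}.

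Fix $j$ and $\beta\ne0$. Define
\[
\fp=\ker\beta\ \text{ if }j=1,\qquad\fp=\{Z\in\fg:[Z,\fg_{j-1}]\subset\ker\beta\}\ \text{ if }j\ge2 .
\]
This is a proper subspace of $\fg$. It contains $\fn$, since $\fn$ is an ideal. It also contains $[\fg,\fg]$, since $[\fg_2,\fg_{j-1}]\subset\fg_{j+1}$. So it is a subalgebra, and $\height(\fp)\ge B$ by (S2).

Put $\fa=\fg_j\cap\fr'$, and let $r_v$ be the operator norm of $\beta$ on $\fa_v$. As $\fs\subset\fg_{j+1}$, we have $\ker\beta=\ker(\beta|_\fa)+\fg_{j+1}$. So \eqref{eq:contraction} and Lemma~\ref{lem:heights} give
\[
B\le\height(\fp)\le\Big(\Theta^{O(1)}\prod_vr_v\Big)^{O(1)}.
\]
Translation by $\exp Z$, for $Z\in\fa\otimes\A$, multiplies $\phi_\beta$ by $\mathsf e(\beta(Z))$. If $\phi_\beta\ne0$, then $\prod_{v\nmid\infty}r_v\le\Theta^{O(1)}$ as in \eqref{eq:level}. Hence $\prod_{v\mid\infty}r_v\ge B^{c_1}$ for some $c_1=c_1(N)>0$.

Finally, differentiate along $\fa$ once at each real place and twice at each complex place. Parseval's identity gives
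\[
B^{2c_1}\sum_{\beta\ne0}\|\phi_\beta\|_2^2\le\sum_{\beta\ne0}\|\phi_\beta\|_2^2\prod_{v\mid\infty}r_v^2\le D^{O(1)}\cS_2(\phi)^2 .
\]
This proves \eqref{eq:nil}, and with it Proposition~\ref{prop:standing}. \qed

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Reduction to the standing assumptions}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
Let $\Theta_0=D\cpl(X)\lev(f)\log(3+\cpl(Y))$, and assume that $\cS_{k_0}(f)=1$. By Proposition~\ref{prop:nondiv} there is $R=\Theta_0^{O(1)}$ such that the restriction $\mu'$ of $\mu_Y$ to the points of height at most $R$ has mass at least $\frac12$. By Lemma~\ref{lem:volume},
\[
\int_X\mu'(x\Omega)\de\mu_X(x)=\int\mu_X(y\Omega)\de\mu'(y)\ge\Theta_0^{-O(1)}.
\]
So some set $x\Omega$ has $\mu'$-measure at least $\Theta_0^{-O(1)}$. It contains a point $y_0\in Y$ of height at most $R$, and $x\Omega\subset y_0\Omega^2$.

Replacing $g$ by an element of $\tH(\A)g$ changes neither $\mu_Y$ nor $\mcpl(Y)$. So we may assume that $y_0=[g]$. Apply Lemma~\ref{lem:base} with $\bM=\bG$ and $m=e$. The new data have $g'=e$, and the points of $y_0\Omega^2$ acquire representatives of norm at most $\Theta_0^{O(1)}$. By Lemma~\ref{lem:core}, the new data satisfy the standing assumptions with $\Theta=\Theta_0^{O(1)}$, $B=\mcpl(Y)^{1/2}$ and $T=\cpl(Y)^2$. Moreover $\Theta^{-1}f\circ\pi$ is a test function. Now apply Proposition~\ref{prop:standing}.
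\end{proof}

\subsection{Removing the logarithm}

We show by induction on $\dim\bG$ that
\begin{equation}\label{eq:smooth}
|\mu_Y(f)-\mu_X(f)|\le\eta\,\cS_{k_0}(f),\qquad\eta=\frac{(D\cpl(X)\lev(f))^{A_0}}{\mcpl(Y)^{1/A_0}},
\end{equation}
where $A_0\ge1$ depends only on $N$ and $\dim\bG$.

For $\bH\subsetneq\bM\subset\bG$, write $Y_\bM=Y_{\bM,g}$, and define $\mcpl_\bM(Y)$ like $\mcpl(Y)$, with $\bM$ in place of $\bG$. Suppose that $\bM\ne\bG$, that $D,\lev(f),\cpl(Y_\bM)\le R$, and that $Y_\bM$ has a point of height at most $R$. By Lemma~\ref{lem:base} and the inductive hypothesis, there is a constant $K\ge1$ such that
\begin{equation}\label{eq:relative}
\mcpl_\bM(Y)>R^K\quad\Longrightarrow\quad|\mu_Y(f)-\mu_{Y_\bM}(f)|\le R^{-1}\cS_{k_0}(f).
\end{equation}

Let $B=\mcpl(Y)$. We may assume that $B\ge(D\cpl(X)\lev(f))^C$ for a large $C$, since otherwise \eqref{eq:smooth} is trivial for large $A_0$. Let $\bM_0$ attain the minimum in the definition of $\mcpl(Y)$. As long as possible, choose $\bM_{i+1}$ of class $\cH$ with
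\[
\bH\subset\bM_{i+1}\subsetneq\bM_i\qquad\text{and}\qquad\cpl(Y_{\bM_{i+1}})\le\cpl(Y_{\bM_i})^K .
\]
This process stops at a group $\bM$ with $B\le\cpl(Y_\bM)\le B^{K^{N^2}}$.

We have $\mcpl(Y_\bM)\ge B$ and $\log\cpl(Y_\bM)\ll\log B$. So Proposition~\ref{prop:log} gives $|\mu_{Y_\bM}(f)-\mu_X(f)|\le B^{-c}\cS_{k_0}(f)$. By Proposition~\ref{prop:nondiv}, $Y_\bM$ has a point of height at most $B$. Either $\bM=\bH$, or \eqref{eq:relative} applies with $R=\cpl(Y_\bM)$. In both cases \eqref{eq:smooth} follows.

\subsection{Smoothing}\label{sec:smoothing}

For $v\mid\infty$ and $0<\epsilon\le1$, let $\rho_{v,\epsilon}$ be the average of the translations by $\exp(\epsilon Z)$. Here $Z\in\fg_v$ is distributed according to a fixed smooth radial probability density supported in $\{|Z|\le\epsilon_0\}$. For $r\le k_0$ and $Z_i\in\fg_v$ with $|Z_i|\le1$, we have
\[
\|\rho_{v,\epsilon}f-f\|_\infty\le\epsilon\sup_{Z\in\fg_v,\,|Z|\le1}\|Zf\|_\infty,\qquad\|Z_1\cdots Z_r\rho_{v,\epsilon}f\|_\infty\ll\epsilon^{-r}\|f\|_\infty .
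\]
These operators do not increase the level, and they commute with all operators at other places. Put $\rho_\epsilon=\prod_{v\mid\infty}\rho_{v,\epsilon}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\mcpl(Y)\ge1$. Put $\theta=1/(4k_0A_0)$.

Let $\Lambda_{v,0}=\rho_{v,1}$, and let $\Lambda_{v,j}=\rho_{v,2^{-j}}-\rho_{v,2^{1-j}}$ for $j\ge1$. For $\mathbf j=(j_v)_{v\mid\infty}$ put $f_{\mathbf j}=\prod_v\Lambda_{v,j_v}f$ and $|\mathbf j|=\sum_vj_v$. Applying the two estimates above one place at a time, we get
\[
\|f_{\mathbf j}\|_\infty\le D^{O(1)}2^{-|\mathbf j|}\cS_1(f),\qquad\cS_{k_0}(f_{\mathbf j})\le D^{O(1)}2^{k_0|\mathbf j|}\|f\|_\infty ,
\]
and $f=\sum_{\mathbf j}f_{\mathbf j}$ uniformly. By \eqref{eq:smooth},
\begin{align*}
|\mu_Y(f)-\mu_X(f)|&\le D^{O(1)}\cS_1(f)\sum_{\mathbf j}\min\big(2^{-|\mathbf j|},\eta\,2^{k_0|\mathbf j|}\big)\\
&\le D^{O(1)}\cS_1(f)\,\eta^\theta\sum_{\mathbf j}2^{-|\mathbf j|/2}\le D^{O(1)}\eta^\theta\cS_1(f).
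\end{align*}
This proves \eqref{eq:main}.

For \eqref{eq:mainC1}, apply \eqref{eq:smooth} to $\rho_\epsilon f$. With $\eta'=D^{O(1)}\eta$ we obtain
\[
|\mu_Y(f)-\mu_X(f)|\le\big(2d\epsilon+\eta'\epsilon^{-k_0d}\big)\|f\|_{C^1}.
\]
If $\eta'\le1$, take $\epsilon=(\eta')^{\theta/d}$. The left side is then at most $3d(\eta')^{\theta/d}\|f\|_{C^1}$. This bound is trivial if $\eta'>1$. Since $3\le D^{4/d}$, we get \eqref{eq:mainC1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Suppose that $\bH\subsetneq\bM\subset\bG$, that $D,\cpl(Y_\bM)\le R$, and that $Y_\bM$ has a point of height at most $R$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:base}, there is $K\ge1$ such that $\mcpl_\bM(Y)>R^K$ implies
\[
|\mu_Y(f)-\mu_{Y_\bM}(f)|\le R^{-1}\lev(f)\cS_1(f).
\]
Put $A=K^{N^2}$, $R_i=B^{K^i/A}$ and $\bM_0=\bG$. Suppose that $\bM_i\supset\bH$ has been chosen with $\cpl(Y_{\bM_i})\le R_i$. We can take $\bM=\bM_i$ if $\bM_i=\bH$, if all points of $Y_{\bM_i}$ have height greater than $R_i$, or if $\mcpl_{\bM_i}(Y)>R_i^K$. Otherwise there is $\bM_{i+1}$ of class $\cH$ with $\bH\subset\bM_{i+1}\subsetneq\bM_i$ and $\cpl(Y_{\bM_{i+1}})\le R_{i+1}$. The process stops after fewer than $N^2$ steps.
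\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $\bM$ attain the minimum in the definition of $\mcpl(Y)$, and let $\nu$ be the measure on $Y_\bM\supset Y$. By Proposition~\ref{prop:nondiv} with $\bH=\bG$, there is $R=\Theta^{O(1)}$ such that $\mu_X\{\height\ge R\}\le\frac14$. Let $0<\epsilon\le\frac13$.

Let $y\in Y_\bM$ have height at most $\Theta^{O(1)}$. Apply Lemma~\ref{lem:base} at $y$, so that $\|g_0\|$ and $\height(\bM')$ are at most $\Theta^{O(1)}$. Consider the set of $k\in\Omega_{\bM'}$ with $g_0^{-1}kg_0\in\Omega(\epsilon)$. Its finite part is a subgroup of index at most $\Theta^{O(1)}$ in $K_{\bM'}$. At the infinite places it contains exponential balls of radii $\epsilon/t_v$, where $\prod_vt_v\le\Theta^{O(1)}$. By Lemma~\ref{lem:volume},
\[
\nu(y\Omega(\epsilon))\ge\Theta^{-O(1)}\epsilon^{d\dim\bM}.
\]
Since $\Omega(\epsilon)^2\subset\Omega(3\epsilon)$, the same lower bound holds for $\nu(x\Omega(3\epsilon))$ whenever $x\in Y_\bM\Omega(\epsilon)$ and $\height(x)\le R$. On the other hand,
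\[
\int_X\nu(x\Omega(3\epsilon))\de\mu_X(x)\le\tam(\Omega(3\epsilon))\le D^{O(1)}\epsilon^{d\dim\bG}.
\]
Hence $\mu_X(Y_\bM\Omega(\epsilon))\le\frac14+\Theta^{O(1)}\epsilon^d$. This is at most $\frac12$ for $\epsilon=\Theta^{-C/d}$ with $C$ large. Note that $\Theta^{1/d}\ge\sqrt2$, so that $\epsilon\le\frac13$.

Let $f$ be $\rho_\epsilon$ applied to the indicator function of $X\setminus Y_\bM\Omega(\epsilon)$. It has level $1$, vanishes on $Y$, and has integral at least $\frac12$. By \S\ref{sec:smoothing}, $\|f\|_{C^1}\ll\epsilon^{-1}$ and $\cS_1(f)\le D^{O(1)}\epsilon^{-d}$.
\end{proof}

\begin{remark}\label{rem:tori}
Theorem~\ref{thm:main} fails for anisotropic tori, even if all intermediate subalgebras are allowed in the definition of $\mcpl$. Let $F=\Q$ and let $p$ be a prime. Let $\bT<\SL_2$ be the torus whose Lie algebra is spanned by $Z=\left(\begin{smallmatrix}0&-p\\1&0\end{smallmatrix}\right)$. Let $n\ge2$ be a multiple of the order of the finite group
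\[
\bT(\A)\big/\bT(\Q)\bT(\R)\big(\bT(\A_f)\cap\SL_2(\widehat\Z)\big),
\]
and put $\bH=\{(t^n,t):t\in\bT\}<\bG=\SL_2\times\SL_2$.

No automorphism of $\mathfrak{sl}_2$ maps $Z$ to $nZ$, and $\Q Z$ is a maximal subalgebra over $\Q$. So every proper subalgebra of $\fg$ containing $\fh$ projects onto $\Q Z$ in one of the two factors. By Lemma~\ref{lem:heights}, its height tends to infinity with $p$. Nevertheless, the first coordinate of $\bH(\Q)\backslash\bH(\A)$ maps to a single point of the modular surface.
\end{remark}

\appendix

\section{Counting places}\label{app:places}

We prove Lemma~\ref{lem:places} by a variant of Chebyshev's argument. All constants in this appendix are absolute. Let $\Lambda$ be the von Mangoldt function on ideals, let $\psi_F(x)=\sum_{\Nr\mathfrak b\le x}\Lambda(\mathfrak b)$, and put
\[
Z(s)=-\zeta_F'(s)-\zeta_F(s)\sum_{\Nr\mathfrak b\le x}\frac{\Lambda(\mathfrak b)}{(\Nr\mathfrak b)^s}.
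\]
The Dirichlet coefficients of $Z$ vanish up to $x$. So for every integer $m\ge3$,
\[
\int_{\Re s=2}\frac{(s-1)Z(s)\,x^s}{(s+1)^m}\de s=0 .
\]
Rademacher's convexity bound \cite{Rademacher} and Cauchy's estimate give
\[
|(s-1)\zeta_F(s)|+|(s-1)^2\zeta_F'(s)|\le D^{O(1)}(1+|\Im s|)^{O(d)}\qquad\text{for }\tfrac12\le\Re s\le2 .
\]
Take $m=O(d)$ large enough, and move the contour to $\Re s=\frac12$. We cross a simple pole at $s=1$ with residue $2^{-m}\varkappa x$, where $\varkappa$ is the residue of $\zeta_F$ at $1$. Hence
\[
2^{-m}\varkappa x\le D^{O(1)}x^{1/2}(1+\psi_F(x)).
\]
By Zimmert \cite{Zimmert}, the regulator divided by the number of roots of unity is bounded below by an absolute constant. So the class number formula gives $\varkappa\gg D^{-1/2}$, and therefore $1+\psi_F(x)\ge D^{-O(1)}x^{1/2}$.

Each place contributes at most $\log x$ to $\psi_F(x)$. Taking $x=P^6$ with $P\ge D^C$, we find at least $P^2$ places with $q_v\le P^6$. At most $dP$ of them have $q_v\le P$. \qed

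\end{document}
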